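\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bI}{\mathbf{I}}
\newcommand{\tm}{\mathbf{m}}
\newcommand{\tn}{\mathbf{n}}
\newcommand{\tg}{\mathbf{g}}
\newcommand{\ssum}{\sum\nolimits^{*}}
\newcommand{\sprod}{\prod\nolimits^{*}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}{\begin{trivlist}\item{\bf{Proof.}}}
  {\hfill\rule{2mm}{2mm}\end{trivlist}}

\title{Integrality of the disk invariants of the real quintic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
  We prove the conjecture of Walcher and of Pandharipande, Solomon and
  Walcher that the BPS numbers of disks on the real quintic are
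  integers. We also prove its analogue for real Calabi--Yau complete
  intersections of odd multidegree in every odd dimension at least
  three. The method is plethystic M\"obius inversion, applied to a
  $q$-deformation of the periods. Finally, we show that all genus zero
  instanton numbers of the quintic are divisible by $125$, as
  conjectured by Clemens.
\end{abstract}

\setcounter{section}{-1}

\section{Introduction}

The real quintic threefold is the basic compact example in open
Gromov--Witten theory. Walcher \cite{walcher} predicted the generating
series of its disk invariants, and Pandharipande, Solomon and Walcher
\cite{psw} proved his formula. These invariants are rational numbers.
The multiple cover formula of Ooguri and Vafa \cite{ov} turns them into
BPS numbers $30$, $1530$, $1088250,\dots$, which are conjectured in
\cite{walcher,psw} to be integers. Popa and Zinger \cite{pz} extended
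the mirror formula to complete intersections of any odd dimension.
Similar series were proposed for weighted hypersurfaces \cite{kw,ks}.
In all these cases, integrality has been observed numerically.

The closest earlier results are those of Schwarz and Vologodsky
\cite{sv} and of Schwarz, Vologodsky and Walcher \cite{svw}. Following
\cite{ksv}, they use the Frobenius map on $p$-adic cohomology, and
obtain integrality for threefolds away from a finite set of primes.
Georgieva and Ionel \cite{gi} treated local real curves. In the closed
theory, the instanton numbers are integers by a theorem of Ionel and
Parker \cite{ip}. The integrality of hypergeometric mirror maps in one
variable is also well understood, see \cite{kr} and the account in
\cite{bs}.

We prove here the integrality of the BPS numbers of disks with no prime
excluded, first in all dimensions (Theorem \ref{th_one}), then in the
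stronger form expected for threefolds (Theorem \ref{th_two}). The
latter contains the conjecture for the quintic. We then prove that the
instanton numbers of the quintic are divisible by $5^3$ (Theorem
\ref{th_clemens}). Lian and Yau \cite{ly}, who attribute this
conjecture to Clemens, obtained it in degrees prime to $5$. We know of
no earlier proof of these three theorems.

The starting point is Chapoton's description of the dendriform module
\cite{chapoton}. There, some numbers defined by M\"obius inversion are
shown to be integers by performing the inversion, as a plethysm, in a
ring of characters. They then appear as multiplicities of permutation
modules of cyclic groups. We do the same with disk invariants. The
characters are supplied by $q$-hypergeometric series, and the main work
is to find the poles of these series at roots of unity.

Other ideas are borrowed as well. Expansion at all roots of unity is
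the method of Givental and Tonita in quantum K-theory \cite{gt}. Jockers
and Mayr \cite{jm} proposed $q$-deformation as the explanation of
integrality in mirror symmetry, see also \cite{gs,cl} for closed
invariants. Section \ref{sec_clemens} uses Dwork's Frobenius structure,
in the manner of \cite{ksv,bv}.

\section{Reminders and notation}

Let $a=(a_i)$ and $b=(b_j)$ be finite lists of positive integers. For a
function $f$ of a positive integer $c$, write
\begin{equation}
  \ssum f(c)=\sum_i f(a_i)-\sum_j f(b_j),\qquad
  \sprod f(c)=\prod_i f(a_i)\Big/\prod_j f(b_j).
\end{equation}
Let $\nu_e$ be the number of $a_i$ divisible by $e$, minus the number
of $b_j$ divisible by $e$. We assume throughout that, for some integer
$w\geq 2$,
\begin{equation}
  \label{hyp}
  \ssum c=0,\qquad \nu_1=-2w,\qquad \nu_2=0,\qquad
  \nu_e\geq 0\ \text{ for } e\geq 3.
\end{equation}
It follows that $\ssum\lfloor c/2\rfloor=w$, that
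$\ssum\lceil c/2\rceil=-w$, and that $\gamma=\frac12\ssum c^2$ is an
integer.

In the main example, the $a_i$ are odd with sum $n$, and $b=(1^n)$. This
describes a Calabi--Yau complete intersection of multidegree $a$ and
dimension $2w-1$ in $\mathbb{P}^{n-1}$. The weighted hypersurfaces
$(6;1^4,2)$, $(8;1^4,4)$ and $(10;1^3,2,5)$ of \cite{kw,ks} also satisfy
(\ref{hyp}).

Consider the two series
\begin{equation}
  F=\sum_{m\geq0} z^{m+\eps}\,\sprod (c\eps+1)(c\eps+2)\cdots(c\eps+cm),
  \qquad
  T=\sum_{d\text{ odd}} z^{d/2}\,\sprod (cd)!!,
\end{equation}
where $n!!=n(n-2)(n-4)\cdots$ and $\eps$ is a formal variable. Sums
over odd integers always run over positive ones. In both series, the
ratio of the coefficients of $z^{x+1}$ and $z^x$ is
\begin{equation}
  \rho(x)=\sprod (cx+1)(cx+2)\cdots(cx+c).
\end{equation}

Let $\theta=z\,d/dz$. As in \cite{zz}, there are unique series
$I_j\in1+z\QQ[[z]]$ such that the series $F_0=F/I_0$ and
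$F_j=\theta F_{j-1}/I_j$ have the form
\begin{equation}
  \label{normal}
  F_j=z^\eps\left(\eps^j+\eta_j(z)\eps^{j+1}+O(\eps^{j+2})\right).
\end{equation}
Indeed, $I_0=F|_{\eps=0}$ and $I_{j+1}=1+\theta\eta_j$. Put
$\eta=\eta_0$. The mirror map is $Q=ze^{\eta}$, and
$I_1^{-1}\theta=Q\,d/dQ$. With the same $I_j$, define
\begin{equation}
  T_0=T/I_0,\qquad T_j=\theta T_{j-1}/I_j.
\end{equation}

\begin{proposition}[\cite{psw}, Th. 1]
  For $a=(5)$ and $b=(1^5)$, the disk invariants of the real quintic
  satisfy $\sum_{d\text{ odd}}N_d^{\rm disk}Q^{d/2}=2T_0$.
\end{proposition}

For the other complete intersections, $T_{w-1}$ is the generating series
of disks with one interior constraint, up to a normalising power of $2$
\cite{pz}. These facts give the series their meaning and are not used in
the proofs.

For odd $k$, let $\chi(k)=(-1)^{(k-1)/2}$. Define rational numbers
$\tm_d$ by
\begin{equation}
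  \label{def_m}
  2^{w-1}T_{w-1}=\sum_{d\text{ odd}}\tm_d
  \sum_{k\text{ odd}}\frac{\chi(k)^w}{k}\,Q^{kd/2}.
\end{equation}
When $w=2$, put $\tn_d=\tm_d/d$, so that
\begin{equation}
  \label{def_n}
  T_0=\sum_{d\text{ odd}}\tn_d\sum_{k\text{ odd}}\frac{1}{k^2}\,Q^{kd/2}.
\end{equation}
For the quintic, $\tn_1,\tn_3,\tn_5$ are $15$, $765$, $544125$, and the
BPS numbers of \cite{psw} are the $2\tn_d$. For the septic fivefold,
$\tm_1=105$ and $\tm_3=10119270$.

\section{Plethysm and cyclic groups}

Let $\cS_x$ be the ring obtained from $\ZZ[x^{\pm1}]$ by inverting all
the $1-x^n$, $n\geq1$. Let $\Phi_n$ be the cyclotomic polynomials.

\begin{proposition}
  \label{gauss}
  Let $f\in\cS_x$ and let $\ell$ be a prime. If $f$ has no pole at the
  roots of unity of order $1,\ell,\ell^2,\dots$, then $f(1)$ is
  $\ell$-integral. If $f$ has no pole at any root of unity, then
  $f\in\ZZ[x^{\pm1}]$.
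\end{proposition}

\begin{proof}
  The $\Phi_n$ are monic. So in lowest terms, $f$ is an element of
  $\ZZ[x^{\pm1}]$ divided by a product of $\Phi_n$. The integer
  $\Phi_n(1)$ is prime to $\ell$ unless $n$ is one of
  $1,\ell,\ell^2,\dots$
\end{proof}

A series with coefficients in $\cS_x$ is called \emph{regular} at a
point if none of its coefficients has a pole there. The power sums act
on $u\,\cS_x[[u]]$ by plethysm: $p_k\circ f(x,u)=f(x^k,u^k)$.

Let $K$ be either the set of all positive integers or the set of odd
ones. Let $\kappa:K\to\{\pm1\}$ be completely multiplicative. Every
$S\in u\QQ[[u]]$ can be written in a unique way as
\begin{equation}
  \label{def_e}
  S(u)=\sum_{d\geq1}e_d\sum_{k\in K}\frac{\kappa(k)}{k}u^{kd},
  \quad\text{where}\quad
  \sum_d e_du^d=\sum_{k\in K}\frac{\mu(k)\kappa(k)}{k}S(u^k).
\end{equation}

\begin{proposition}
  \label{plethysm}
  Let $f\in u\,\cS_x[[u]]$. Suppose that, for each $k\in K$, the series
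  \begin{equation}
    f-\kappa(k)\,\frac{S(u^k)}{x^k-1}
  \end{equation}
  is regular at the roots of unity of order $k$. Then
  \begin{equation}
    g=(x-1)\sum_{k\in K}\mu(k)\kappa(k)\,p_k\circ f
  \end{equation}
  is regular at all roots of unity with order in $K$, and its value at
  $x=1$ is $\sum e_du^d$. The $e_d$ lie in $\ZZ$ for the first choice of
  $K$, and in $\ZZ[1/2]$ for the second.
\end{proposition}

\begin{proof}
  Let $\omega$ have order $n\in K$, and let $L$ be the least common
  multiple of $n$ and $k$. As $\omega^k$ has order $L/k$, the series
  $\kappa(k)\,p_k\circ f$ has the same polar part at $\omega$ as
  $\kappa(L)S(u^L)/(x^L-1)$. For $n=1$, this gives the value of $g$. For
  $n>1$, choose a prime $\ell$ dividing $n$. If $k$ is prime to $\ell$,
  then $k$ and $k\ell$ have the same $L$ and opposite values of $\mu$.
  So the polar parts cancel in pairs. The last statement follows from
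  Proposition \ref{gauss}.
\end{proof}

Remark: take the first choice of $K$ and $\kappa=1$, and write
$f=\sum f_nu^n$. Then $(x^n-1)f_n$ is a Laurent polynomial. Its class in
the character ring $\ZZ[x]/(x^n-1)$ of the cyclic group $C_n$ is
$\sum_{d|n}e_dM_{n,d}$, where $M_{n,d}$ is the transitive permutation
module of dimension $d$. When $(x^n-1)f_n$ is the Gaussian binomial
coefficient $\binom{2n-1}{n}_x$, one recovers the numbers
$1,1,3,8,25,\dots$ and the modules of \cite{chapoton}. In this case the
hypothesis is a form of the $q$-Gauss congruences of \cite{gorodetsky}.

\section{Deformed periods at roots of unity}

Let $v$ be a variable, $t=v^2$ and $q=v^4$. The deformation of $\rho$ is
\begin{equation}
  r(X)=\sprod\prod_{j=1}^{c}\left(t^jX^{c/2}-t^{-j}X^{-c/2}\right)
  =(tX)^{-\gamma}\,\sprod\prod_{j=1}^c\left(q^jX^c-1\right).
\end{equation}
Its denominator is $(qX-1)^{2w}$ up to a monomial, by (\ref{A1}) (see
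the Appendix). Define
\begin{equation}
  \bF=\xi\sum_{m\geq0}z^m\prod_{i=0}^{m-1}r(q^iP),\qquad
  \bT=\sum_{d\text{ odd}}\beta_d\,z^{d/2},\qquad
  \beta_d=\sprod\prod_{\substack{0<j\leq cd\\ j\equiv c\bmod 2}}
  (v^j-v^{-j}).
\end{equation}
Here $\xi$ is a formal symbol which replaces $z^\eps$. One has
$\bF\in\xi\,\cS_v[[P-1,z]]$ and $\beta_{d+2}=r(t^d)\beta_d$. The
operator $q^\theta$ sends $z^{1/2}$ to $tz^{1/2}$ and $\xi$ to $P\xi$.
Let $\nabla=q^\theta-1$.

As before, there are unique $\bI_j\in1+z\,\cS_v[[z]]$ such that
$\bF_0=\bF/\bI_0$ and $\bF_j=\nabla\bF_{j-1}/\bI_j$ have the form
\begin{equation}
  \bF_j=\xi\left((P-1)^j+h_j(z)(P-1)^{j+1}+O((P-1)^{j+2})\right).
\end{equation}
They satisfy
\begin{equation}
  \label{I_from_h}
  \bI_{j+1}=1+h_j(qz)-h_j(z).
\end{equation}
Put $h=h_0$, $\bT_0=\bT/\bI_0$ and $\bT_j=\nabla\bT_{j-1}/\bI_j$. All
these series have coefficients in $\cS_v$.

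For the rest of this section, fix a root of unity $\omega$, and let $k$
be the order of $\omega^4$. We expand at $v=\omega$ by setting
\begin{equation}
  \label{local}
  v=\omega e^{\hbar/4k},\qquad Z=\lambda z^k,\qquad
  P=e^{\hbar\eps},\qquad \xi=Z^\eps,
\end{equation}
where $\lambda=\omega^{-2\gamma k^2}=\pm1$. If $\omega$ has odd order,
then this order is $k$, the sign $\lambda$ is $1$, and we take
$Z^{1/2}=z^{k/2}$. Let $\vartheta=Z\,d/dZ$. Since $q^k=e^\hbar$, the
operator $q^\theta$ acts as $e^{\hbar\vartheta}$ on $Z^{m+\eps}$. It
does so on $Z^{m+1/2}$ as well when $\omega$ has odd order.

For $0\leq s\leq k$, let $R_s(y)=\prod_{i=0}^{s-1}r(q^ie^y)$. By
(\ref{A1}), one has $R_s\in\CC[[\hbar,y]]$ for $s<k$. Introduce the
operator
\begin{equation}
  \mathcal{R}=\sum_{s=0}^{k-1}z^sR_s(\hbar\vartheta).
\end{equation}

\begin{proposition}
  \label{blocks}
  There is a series $\tilde F\in Z^\eps(1+Z\,\CC[[\hbar,\eps,Z]])$,
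  congruent to $F(Z)$ modulo $\hbar^2$, such that
  $\bF=\mathcal{R}\tilde F$. If $\omega$ has odd order, there is a
  series $\tilde T\in Z^{1/2}\CC[[\hbar,Z]]$, congruent to $T(Z)$
  modulo $\hbar^2$, such that
  \begin{equation}
    \bT-\chi(k)^w(2/\hbar)^w\,\mathcal{R}\tilde T
  \end{equation}
  is regular at $\omega$.
\end{proposition}

\begin{proof}
  By (\ref{A2}), one has $R_k(\hbar x)=\lambda\rho(x)U(x)$ with
  $U\in1+\hbar^2\CC[x][[\hbar]]$. Cut the product which defines the
  coefficient of $z^{km+s}$ in $\bF$ into $m$ blocks of length $k$ and
  one block of length $s<k$. It becomes
  \begin{equation}
    R_s(\hbar(m+\eps))\,\lambda^m\prod_{i=0}^{m-1}\rho(i+\eps)U(i+\eps).
  \end{equation}
  So one can take
  $\tilde F=\sum_mZ^{m+\eps}\prod_{i<m}\rho(i+\eps)U(i+\eps)$.

  Let $\omega$ have odd order. The $\beta_d$ with $d<k$ are regular by
  (\ref{A4}). For $d\geq k$, write $d/2=k(m+\frac12)+s$ with
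  $0\leq s<k$. Then
  \begin{equation}
    \beta_d=\beta_k\,R_s(\hbar(m+\tfrac12))
    \prod_{i=0}^{m-1}\rho(i+\tfrac12)U(i+\tfrac12).
  \end{equation}
  The expansion (\ref{A3}) of $\beta_k$ gives the result.
\end{proof}

This decomposition determines the poles that we need.

\begin{proposition}
  \label{poles}
  The following statements hold at $v=\omega$.
  \begin{enumerate}
  \item[(a)] All the $\bI_j$ are regular. For $\omega=1$, the value of
    $\bI_j$ is $I_j$.
  \item[(b)] The series $h-\eta(Z)/\hbar$ is regular. It vanishes at
    $\omega$ if $k\leq2$.
  \item[(c)] If $\omega$ has odd order, then
    $\bT_{w-1}-\chi(k)^w\,2^w\,T_{w-1}(Z)/\hbar$ is regular.
  \item[(d)] If $\omega$ has odd order and $w=2$, then
    \begin{equation}
      \bT_0-\frac{4T_0(Z)}{\hbar^2}
      -\left(h-\frac{\eta(Z)}{\hbar}\right)\frac{4T_1(Z)}{\hbar}
    \end{equation}
    is regular.
  \end{enumerate}
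\end{proposition}

\begin{proof}
  Apply the normalisation (\ref{normal}) to $\tilde F$, with the
  derivation $\vartheta$ and the ground ring $\CC[[\hbar]]$. This gives
  series $\tilde I_j$, $\tilde\eta_j$, $\tilde F_j$, and also
  $\tilde T_j$ when $\omega$ has odd order. They are congruent modulo
  $\hbar^2$ to $I_j$, $\eta_j$, $F_j$, $T_j$ evaluated at $Z$. Define
  operators
  \begin{equation}
    \Delta_0=\tilde I_0^{-1},\qquad
    \Delta_j=\tilde I_j^{-1}\,\hbar\vartheta\,\Delta_{j-1}.
  \end{equation}
  Then $\Delta_j\tilde F=\hbar^j\tilde F_j$ and
  $\Delta_j\tilde T=\hbar^j\tilde T_j$. The Leibniz rule gives
  \begin{equation}
    \label{leibniz}
    (\hbar\vartheta)^m\in\sum_{i=0}^m\hbar^{m-i}\CC[[\hbar,Z]]\Delta_i,
    \qquad
    (\hbar\vartheta)^m\Delta_j\in
    \sum_{i=1}^m\hbar^{m-i}\CC[[\hbar,Z]]\Delta_{j+i},
  \end{equation}
  the second for $m\geq1$.

  Let $\mathcal{O}=\CC[[\hbar,z]]$, and let $\mathcal{D}_j$ be the set of
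  operators $\sum_{i\geq j}f_i\Delta_i$ with $f_i\in\mathcal{O}$. These
  sums converge $\hbar$-adically. By (\ref{leibniz}), one has
  $\mathcal{R}\in\mathcal{D}_0$ and
  $e^{\hbar\vartheta}\Delta_j\in\Delta_j+\mathcal{D}_{j+1}$. On both
  $\tilde F$ and $\tilde T$, the composite $q^\theta f(z)\Delta_i$ acts as
  $f(qz)e^{\hbar\vartheta}\Delta_i$. Hence composition with $\nabla$ maps
  $\Delta_j+\mathcal{D}_{j+1}$ into $\mathcal{D}_{j+1}$.

  We claim that $\bI_j\in\mathcal{O}$, and that there is an operator
  $D_j\in\Delta_j+\mathcal{D}_{j+1}$ with
  \begin{equation}
    \label{same_operator}
    \bF_j=D_j\tilde F,\qquad
    \bT_j=\chi(k)^w(2/\hbar)^wD_j\tilde T+\text{(regular)},
  \end{equation}
  the second equality being for $\omega$ of odd order. We use induction
  on $j$. Let $D=\mathcal{R}$ if $j=0$, and $D=\nabla D_{j-1}$ otherwise.
  Then $D\in\mathcal{D}_j$ and $\bI_j\bF_j=D\tilde F$. The coefficient of
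  $\xi\eps^j$ in this equality shows that $\bI_j$ is the coefficient of
  $\Delta_j$ in $D$. So $\bI_j$ lies in $\mathcal{O}$. It is invertible
  there, as its constant term in $z$ is $1$. Regular series remain
  regular under $\nabla$ and under division by $\bI_j$. Therefore
  $D_j=\bI_j^{-1}D$ satisfies (\ref{same_operator}).

  Let $\alpha_j\in\mathcal{O}$ be the coefficient of $\Delta_{j+1}$ in
  $D_j$. The coefficient of $\xi\eps^{j+1}$ in $\bF_j=D_j\tilde F$ gives
  \begin{equation}
    \label{h_alpha}
    h_j=\tilde\eta_j/\hbar+\alpha_j-j/2.
  \end{equation}
  For $\omega=1$, one has $\mathcal{R}=1$, so $\bI_0=\tilde I_0$. By
  (\ref{I_from_h}) and (\ref{h_alpha}), the value of $\bI_{j+1}$ is then
  $1+\theta\eta_j$. This proves (a).

  By (\ref{h_alpha}), $h-\eta(Z)/\hbar$ is regular and congruent to
  $\alpha_0$ modulo $\hbar$. If $k=1$, then $\alpha_0=0$. If $k=2$, then
  $\mathcal{R}=1+zR_1(\hbar\vartheta)$. In that case the factor
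  $q^je^{cy}-1$ has order $1$ at $\hbar=y=0$ for even $j$, and is a unit
  for odd $j$. So $R_1$ has order $\ssum\lfloor c/2\rfloor=w\geq2$ in
  $(\hbar,y)$. By (\ref{leibniz}), $\hbar$ divides $\alpha_0$. This
  proves (b).

  Finally,
  $D_j\tilde T=\hbar^j\left(T_j(Z)+\hbar\alpha_jT_{j+1}(Z)+O(\hbar^2)\right)$.
  With (\ref{same_operator}), this gives (c) and (d).
\end{proof}

\section{Integrality of the disk invariants}

We first need some facts about the closed series. Statements of this
kind for $Q$ and its roots are known, see \cite{kr}. The proof is short
in the present setting.

\begin{proposition}
  \label{closed}
  The series $I_j$ lie in $1+z\ZZ[[z]]$. With $u=(-1)^\gamma z$, one has
  \begin{equation}
    \label{euler}
    Q=z\prod_{d\geq1}(1-u^d)^{-e_d},
  \end{equation}
  where the $e_d$ are even integers. In particular,
  $\ZZ[[Q^{1/2}]]=\ZZ[[z^{1/2}]]$.
\end{proposition}

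\begin{proof}
  The first statement follows from Propositions \ref{poles}(a) and
  \ref{gauss}.

  In the deformed series, put $z=(-t)^\gamma u$. By (\ref{A1}), $h$ then
  belongs to $u\,\cS_q[[u]]$. With the notation (\ref{local}), one has
  $\omega^{2k}=\pm1$, with the sign $-1$ when $k$ is even. For both
  parities of $k$, this gives
  \begin{equation}
    Z=(-1)^{\gamma k}(\omega^{2k})^{\gamma(1-k)}e^{\gamma\hbar/2}u^k
    =(-1)^\gamma e^{\gamma\hbar/2}u^k.
  \end{equation}
  By Proposition \ref{poles}(b), one can apply Proposition
  \ref{plethysm} to $f=h$ and $S=\eta((-1)^\gamma u)$, with $x=q$,
  $\kappa=1$ and $K$ the set of all positive integers. This gives
  (\ref{euler}) with $e_d\in\ZZ$. It also shows that
  \begin{equation}
    g=(q-1)\sum_{k\text{ odd}}\mu(k)\,p_k\circ(h-p_2\circ h)
  \end{equation}
  has coefficients in $\ZZ[q^{\pm1}]$.

  Near $q=-1$, write $q^2=e^\hbar$. By Proposition \ref{poles}(b) for
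  $k=2$ and $k=1$, both $h$ and $p_2\circ h$ are equal to
  $\eta((-1)^\gamma e^{\gamma\hbar/2}u^2)/\hbar+O(\hbar)$. So $g$
  vanishes at $q=-1$, and its value $\sum e_du^d$ at $q=1$ is divisible
  by $2$.
\end{proof}

This disposes of the prime $2$. The coefficients of $T$ are
$2$-integral by (\ref{A5}). By Proposition \ref{closed}, so are those of
$2^jT_j$ as a series in $Q^{1/2}$. Only odd $k$ occur in (\ref{def_m})
and (\ref{def_n}). Hence the $\tm_d$ and $\tn_d$ are $2$-integral.

\begin{theorem}
  \label{th_one}
  For all $(a,b)$ satisfying (\ref{hyp}), the numbers $\tm_d$ are
  integers.
\end{theorem}

\begin{proof}
  At a root of unity of odd order $k$, the parameter $\hbar$ is
  equivalent to $4(v^k-1)$. By Proposition \ref{poles}(c), one can apply
  Proposition \ref{plethysm} to $f=2\bT_{w-1}$ and $S=2^{w-1}T_{w-1}$,
  with $x=v$, $u=z^{1/2}$, $\kappa=\chi^w$ and $K$ the set of odd
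  integers. So the numbers $e'_d$ attached to $S$ by (\ref{def_e}) lie
  in $\ZZ[1/2]$.

  It remains to pass from $z$ to $Q$. Let $\iota=(\sqrt{-1})^w$, so that
  $\iota^k=\iota\chi(k)^w$ for odd $k$. Then
  \begin{equation}
    \exp(2\iota S)
    =\prod_d\left(\frac{1+\iota z^{d/2}}{1-\iota z^{d/2}}\right)^{e'_d}
    =\prod_d\left(\frac{1+\iota Q^{d/2}}{1-\iota Q^{d/2}}\right)^{\tm_d}.
  \end{equation}
  The first product has coefficients in $\ZZ[1/2,\iota]$. By Proposition
  \ref{closed}, this remains true in the variable $Q^{1/2}$. Assume that
  $\tm_{d'}\in\ZZ[1/2]$ for $d'<d$, and divide by the corresponding
  factors of the second product. The quotient
  $1+2\iota\tm_dQ^{d/2}+\cdots$ has coefficients in $\ZZ[1/2,\iota]$. So
  the rational number $\tm_d$ lies in $\ZZ[1/2]$. It is also
  $2$-integral.
\end{proof}

For threefolds, one must show moreover that $d$ divides $\tm_d$. This
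comes from the double poles of $\bT_0$.

\begin{proposition}
  \label{congruence}
  Assume that $w=2$, and write $T_0(z)=W(Q)$. For every odd prime
  $\ell$, the series $W(Q)-\ell^{-2}W(Q^\ell)$ has $\ell$-integral
  coefficients.
\end{proposition}

\begin{proof}
  Let $p_\ell$ act by $v\mapsto v^\ell$ and $z^{1/2}\mapsto z^{\ell/2}$.
  Consider
  \begin{equation}
    H=\bT_0-p_\ell\circ\bT_0-(h-p_\ell\circ h)\,(p_\ell\circ\bT_1).
  \end{equation}
  Let $\omega$ have order $k=\ell^n$ with $n\geq1$. The expansion of
  $p_\ell\circ f$ at $\omega$ is read from that of $f$ at $\omega^\ell$.
  It involves the same $\hbar$ and the same $Z=z^k$. So statements (b),
  (c) and (d) of Proposition \ref{poles} give regular series at $\omega$
  both for $(h,\bT_0,\bT_1)$ and for their images by $p_\ell$. By (b),
  $h-p_\ell\circ h$ is regular. By (d), $\bT_0-p_\ell\circ\bT_0$ has the
  same polar part as $(h-p_\ell\circ h)\,4T_1(Z)/\hbar$. By (c), $H$ is
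  therefore regular at $\omega$.

  At $v=1$, the series $H$ has at most a double pole, and $p_\ell$
  multiplies $\hbar$ by $\ell$. Apply Proposition \ref{gauss} to
  $(v-1)^2H$. It shows that
  \begin{equation}
    \label{frobenius}
    T_0(z)-\frac{T_0(z^\ell)+\ell\delta\,T_1(z^\ell)}{\ell^2},
    \qquad\text{where }\delta=\eta(z)-\frac{\eta(z^\ell)}{\ell},
  \end{equation}
  is $\ell$-integral. The series $\delta$ is itself $\ell$-integral, by
  (\ref{euler}).

  Put $\hat Q=Q(z^\ell)$, so that $Q^\ell=\hat Qe^{\ell\delta}$. Write
  $W^{(j)}=(Q\,d/dQ)^jW$. Taylor's formula gives
  \begin{equation}
    W(Q^\ell)=T_0(z^\ell)+\ell\delta\,T_1(z^\ell)
    +\sum_{j\geq2}\frac{\ell^j}{j!}\,\delta^j\,W^{(j)}(\hat Q).
  \end{equation}
  By Theorem \ref{th_one}, the series
  $W^{(2)}=\frac14\sum_{d,k\text{ odd}}d\,\tm_dQ^{kd/2}$ is
  $\ell$-integral, and so are its derivatives. As $\ell$ is odd,
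  $\ell^j/j!$ has valuation at least $2$ for $j\geq2$. The proposition
  now follows from (\ref{frobenius}).
\end{proof}

By (\ref{def_n}), the series in Proposition \ref{congruence} is
$\sum_d\tn_d\sum_kQ^{kd/2}/k^2$, where $k$ runs over the integers prime
to $2\ell$. By induction on $d$, every $\tn_d$ is $\ell$-integral. Since
the prime $2$ has already been treated, we obtain the following result.

\begin{theorem}
  \label{th_two}
  For all $(a,b)$ satisfying (\ref{hyp}) with $w=2$, the numbers $\tn_d$
  are integers. In particular, the BPS numbers $2\tn_d$ of disks on the
  real quintic are even integers.
\end{theorem}

\section{Divisibility of the instanton numbers}
\label{sec_clemens}

We now take $a=(5)$ and $b=(1^5)$, and work modulo $\eps^4$. Let $\tg_d$
be the genus zero instanton numbers of the quintic:
\begin{equation}
  2875,\ 609250,\ 317206375,\ 242467530000,\ 229305888887625,\dots
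\end{equation}
They are integers by \cite{ip}. Put
$\Psi=\frac15\sum_{d,k\geq1}\tg_dQ^{kd}/k^3$, and denote $Q\,d/dQ$ by a
prime.

\begin{proposition}[\cite{givental,lly} and \cite{zz}]
  \label{mirror}
  One has
  \begin{equation}
    F_0=Q^\eps(1+\eps^2\Psi'-2\eps^3\Psi),\qquad
    I_0^2I_1I_2I_3=(1-5^5z)^{-1}.
  \end{equation}
\end{proposition}

By differentiation, one finds
\begin{equation}
  \label{flat}
  F_1=Q^\eps(\eps+\eps^2\Psi''-\eps^3\Psi'),\qquad
  F_2=Q^\eps\eps^2,\qquad F_3=Q^\eps\eps^3,
\end{equation}
and $1+\Psi'''=I_2/I_1$. So $\Psi'''$ has integer coefficients, by
Proposition \ref{closed}.

The next statement is a $5$-adic version of Proposition \ref{blocks}.

\begin{proposition}
  \label{five}
  There are $E_2,E_3\in5^4\ZZ_5$ and $B_0,\dots,B_3\in\ZZ_5[[z]]$ such
  that
  \begin{equation}
    \label{five_eq}
    (1+E_2\eps^2+E_3\eps^3)\,F_0(z,5\eps)=\sum_{j=0}^3B_j\,F_j(z^5,\eps),
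  \end{equation}
  with $B_1\equiv0\bmod5^2$, $B_2\equiv0\bmod5^3$ and
  $B_3\equiv E_3\bmod5^5$.
\end{proposition}

\begin{proof}
  Here $\rho(x)=120\,\phi(x)/(x+1)^4$, where
  \begin{equation}
    \phi(x)=\frac1{24}\prod_{j=1}^4(5x+j)
    =1+\frac{250}{24}x(x+1)+\frac{625}{24}x^2(x+1)^2.
  \end{equation}
  Let $\mathcal{A}$ be the ring of series in $\ZZ_5[[x]]$ whose
  coefficients tend to $0$. There is $G\in5^3\mathcal{A}$ with $G(0)=0$
  and $G(x+1)-G(x)=\log\phi(x)$. Indeed, the indefinite sum of a
  polynomial of degree $N$ over $\ZZ_5$ has denominators dividing
  $(N+1)!$. So the sum of $\phi-1$ lies in $5^3\mathcal{A}$. For
  $n\geq2$, the valuation of $(4n+1)!$ is at most $n$, so the sum of
  $(\phi-1)^n/n$ lies in $(5^{2n}/n)\mathcal{A}$.

  Let $E(x)=\exp(G(5x)-5G(x))=\sum E_jx^j$. Then
  $E\in1+5^4x^2\mathcal{A}$, and
  \begin{equation}
    \prod_{i=0}^4\rho(5x+i)
    =\rho(x)\,\frac{\prod_{i=0}^4\phi(5x+i)}{\phi(x)^5}
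    =\rho(x)\,\frac{E(x+1)}{E(x)}.
  \end{equation}
  Let $V(y)=\sum_{s=0}^4z^s\prod_{i<s}\rho(y+i)$. Cutting the
  coefficients of $F(z,5\eps)$ into blocks of length $5$ gives
  \begin{equation}
    \label{dwork}
    E(\eps)F(z,5\eps)=\sum_{j\geq0}C_j(z)\,(\theta^jF)(z^5,\eps),
    \quad\text{where}\quad \sum_jC_jx^j=E(x)V(5x).
  \end{equation}
  The $C_j$ tend to $0$ in $\ZZ_5[z]$. The term of index $s$ in $V$ lies
  in $5^sz^s\ZZ_5[[y]]$, so that
  \begin{equation}
    V(y)\equiv1+120z\,(1-4y+10y^2-20y^3+\cdots)\mod 25.
  \end{equation}
  Hence $5^2$ divides $C_1$, $5^3$ divides $C_2$, $5^5$ divides
  $C_3-E_3$, and $5^4$ divides $C_j$ for $j\geq4$.

  Modulo $\eps^4$, one has $\theta^4F=120z\,\phi(\theta)F$. So for
  $j\geq4$, the series $\theta^jF$ is a combination of
  $F,\dots,\theta^3F$ with coefficients in $5\ZZ[[z]]$. One can therefore
  remove the terms $j\geq4$ from (\ref{dwork}) by changing
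  $C_0,\dots,C_3$ by multiples of $5^5$.

  By Proposition \ref{closed}, $\theta^jF$ is a combination of
  $F_0,\dots,F_j$ over $\ZZ[[z]]$, in which $F_j$ has coefficient
  $I_0\cdots I_j$. Substitute this in (\ref{dwork}) and divide by
  $I_0(z)$. This gives (\ref{five_eq}) and the congruences for $B_1$ and
  $B_2$, with $B_3=C_3\,(I_0I_1I_2I_3)(z^5)/I_0(z)$. Now
  $I_0\equiv1\bmod5$, because $5$ divides $(5m)!/m!^5$ for $m\geq1$. By
  Proposition \ref{mirror}, also $I_0I_1I_2I_3\equiv1\bmod 5$. As $5^4$
  divides $C_3$, the congruence for $B_3$ follows.
\end{proof}

\begin{theorem}
  \label{th_clemens}
  For every $d\geq1$, the number $\tg_d$ is divisible by $125$.
\end{theorem}

\begin{proof}
  Put $\hat Q=Q(z^5)$ and $Q^5=\hat Qe^\sigma$. A hat on $\Psi$ or its
  derivatives means evaluation at $\hat Q$. Insert Proposition
  \ref{mirror} and (\ref{flat}) in (\ref{five_eq}), and divide by
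  $\hat Q^\eps$. The coefficients of $1$ and $\eps$ give $B_0=1$ and
  $B_1=\sigma$. So $25$ divides $\sigma$. The coefficients of $\eps^2$
  and $\eps^3$ give
  \begin{align}
    E_2+\sigma^2/2+25\Psi'&=\hat\Psi'+\sigma\hat\Psi''+B_2,\\
    E_3+E_2\sigma+\sigma^3/6+25\sigma\Psi'-250\Psi
    &=-2\hat\Psi-\sigma\hat\Psi'+B_3.
  \end{align}
  Eliminating $\Psi'$, one gets
  \begin{equation}
    250\Psi=\left(2\hat\Psi+2\sigma\hat\Psi'+\sigma^2\hat\Psi''\right)
    +\sigma B_2+(E_3-B_3)-\sigma^3/3.
  \end{equation}
  The last three terms are divisible by $5^5$. Since $\Psi'''$ is
  integral, Taylor's formula shows that the first bracket differs from
  $2\Psi(Q^5)$ by an element of $5^5\ZZ_5[[z]]$. Therefore
  \begin{equation}
    25\sum_{d\geq1}\tg_d\sum_{5\nmid k}\frac{Q^{kd}}{k^3}
    =125\Psi(Q)-\Psi(Q^5)\in5^5\ZZ_5[[Q]].
  \end{equation}
  One concludes by induction on $d$.
\end{proof}

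\section*{Appendix}

We collect here the elementary computations used above.

The first one is
\begin{equation}
  \label{A1}
  t^\gamma\,(qX-1)^{2w}\,r(X)\in\ZZ[q,X^{\pm1}].
\end{equation}
If $j/c=j'/c'$ in lowest terms, then $q^jX^c-1$ is the product of the
$\Phi_e(q^{j'}X^{c'})$ for $e$ dividing $c/c'$. So
$\Phi_e(q^{j'}X^{c'})$ occurs in $r$ with exponent $\nu_{ec'}$. This is
negative only for $e=c'=j'=1$.

\medskip

With the notation (\ref{local}), one has
\begin{equation}
  \label{A2}
  R_k(\hbar x)\in\lambda\,\rho(x)\left(1+\hbar^2\CC[x][[\hbar]]\right).
\end{equation}
Put $\tau=\omega^2$ and $s_j=\hbar(cx+j/k)/2$. Then
$R_k(\hbar x)=\sprod\prod_{j=1}^{ck}\tau^{-j}(\tau^{2j}e^{s_j}-e^{-s_j})$.
The powers $\tau^{-j}$ multiply to $\tau^{-\gamma k^2}=\lambda$. When $k$
divides $j$, the bracket is $\hbar(cx+j/k)(1+O(\hbar^2))$, and these
brackets multiply to $\rho(x)(1+O(\hbar^2))$. The other brackets are
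\begin{equation}
  (\tau^{2j}-1)\left(1+\epsilon_js_j+O(\hbar^2)\right),\qquad
  \epsilon_j=\frac{\tau^{2j}+1}{\tau^{2j}-1}.
\end{equation}
The sequence $\epsilon_j$ is odd and $k$-periodic, so its sum over a
period is zero. Thus each range $ik<j<(i+1)k$ gives, modulo $\hbar^2$, a
unit which depends neither on $i$ nor on $c$. These units cancel, as
$\ssum c=0$.

\medskip

If $\omega$ has odd order $k$, then
\begin{equation}
  \label{A3}
  \beta_k=\chi(k)^w\,(2/\hbar)^w\left(\sprod c!!\right)
  \left(1+O(\hbar^2)\right).
\end{equation}
For a given $c$, the factors $v^j-v^{-j}$ with $j=ik$ are
$2\sinh(i\hbar/4)$. Their product is
$(\hbar/2)^{\lceil c/2\rceil}c!!\,(1+O(\hbar^2))$. Let $\Pi_c$ be the
product of the other factors, which are units, and let $\Pi_0=1$. The
quotient $\Pi_{c+2}/\Pi_c$ is the product over $j=(c+1)k\pm j'$, for odd
$j'<k$. The two factors with a given $j'$ multiply to
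\begin{equation}
  2\cosh((c+1)\hbar/2)-v^{2j'}-v^{-2j'}=-(v^{j'}-v^{-j'})^2+O(\hbar^2).
\end{equation}
So $\Pi_{c+2}\equiv\chi(k)\Pi_1^2\Pi_c$ and
$\Pi_c\equiv\chi(k)^{\lfloor c/2\rfloor}\Pi_1^c$ modulo $\hbar^2$. Taking
$\sprod$ gives (\ref{A3}).

\medskip

The function $\Lambda(x)=\ssum\lfloor cx\rfloor$ jumps by $\nu_e$ at
each reduced fraction of denominator $e$. So it is nondecreasing on
$[0,1)$. At a root of unity of odd order $k$, the factor $v^j-v^{-j}$ has
a simple zero if $k$ divides $j$, and is a unit otherwise. Hence, for odd
$d<k$, the order of $\beta_d$ there is
\begin{equation}
  \label{A4}
  \Lambda\left(\frac12+\frac d{2k}\right)-\Lambda\left(\frac12\right)\geq0.
\end{equation}

Let $\Lambda_2$ be the part of $\Lambda$ which comes from even $c$. Its
jumps are numbers $\nu_e$ with $e$ even, so $\Lambda_2(x)\geq0$ for
$x\geq0$. Let $d$ be odd. Then $(cd)!!$ is odd when $c$ is odd, and has
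the same $2$-adic valuation as $(cd)!$ when $c$ is even. So the $2$-adic
valuation of $\sprod(cd)!!$ is
\begin{equation}
  \label{A5}
  \sum_{i\geq1}\Lambda_2(d/2^i)\geq0.
\end{equation}

\begin{thebibliography}{SVW17}

\bibitem[BS24]{bs} S. Bleau and N. Sheridan. On the positivity and
  integrality of coefficients of mirror maps. arXiv:2409.07601.

\bibitem[BV23]{bv} F. Beukers and M. Vlasenko. On $p$-integrality of
  instanton numbers. \emph{Pure Appl. Math. Q.} 19, 2023.

\bibitem[Cha08]{chapoton} F. Chapoton. Le module dendriforme sur le
  groupe cyclique. \emph{Ann. Inst. Fourier} 58, 2008.

\bibitem[CL]{cl} Y.-C. Chou and Y.-P. Lee. Gopakumar--Vafa invariants
  $=$ quantum K-invariants on Calabi--Yau threefolds. Preprint.

\bibitem[GI21]{gi} P. Georgieva and E.-N. Ionel. A Klein TQFT: the local
  real Gromov--Witten theory of curves. \emph{Adv. Math.} 391, 2021.

\bibitem[Giv96]{givental} A. Givental. Equivariant Gromov--Witten
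  invariants. \emph{Internat. Math. Res. Notices}, 1996.

\bibitem[Gor19]{gorodetsky} O. Gorodetsky. $q$-congruences, with
  applications to supercongruences and the cyclic sieving phenomenon.
  \emph{Int. J. Number Theory} 15, 2019.

\bibitem[GS22]{gs} S. Garoufalidis and E. Scheidegger. On the quantum
  K-theory of the quintic. \emph{SIGMA} 18, 2022.

\bibitem[GT14]{gt} A. Givental and V. Tonita. The
  Hirzebruch--Riemann--Roch theorem in true genus-0 quantum K-theory.
  \emph{MSRI Publ.} 62, 2014.

\bibitem[IP18]{ip} E.-N. Ionel and T. Parker. The Gopakumar--Vafa
  formula for symplectic manifolds. \emph{Ann. of Math.} 187, 2018.

\bibitem[JM19]{jm} H. Jockers and P. Mayr. Quantum K-theory of
  Calabi--Yau manifolds. \emph{J. High Energy Phys.}, 2019.

\bibitem[KR]{kr} C. Krattenthaler and T. Rivoal. On the integrality of
  the Taylor coefficients of mirror maps. arXiv:0709.1432 and
  arXiv:0907.2577.

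\bibitem[KS09]{ks} J. Knapp and E. Scheidegger. Towards open string
  mirror symmetry for one-parameter Calabi--Yau hypersurfaces.
  \emph{Adv. Theor. Math. Phys.} 13, 2009.

\bibitem[KSV06]{ksv} M. Kontsevich, A. Schwarz and V. Vologodsky.
  Integrality of instanton numbers and $p$-adic B-model.
  \emph{Phys. Lett. B} 637, 2006.

\bibitem[KW08]{kw} D. Krefl and J. Walcher. Real mirror symmetry for
  one-parameter hypersurfaces. \emph{J. High Energy Phys.}, 2008.

\bibitem[LLY97]{lly} B. Lian, K. Liu and S.-T. Yau. Mirror principle I.
  \emph{Asian J. Math.} 1, 1997.

\bibitem[LY96]{ly} B. Lian and S.-T. Yau. Arithmetic properties of
  mirror map and quantum coupling. \emph{Comm. Math. Phys.} 176, 1996.

\bibitem[OV00]{ov} H. Ooguri and C. Vafa. Knot invariants and
  topological strings. \emph{Nuclear Phys. B} 577, 2000.

\bibitem[PSW08]{psw} R. Pandharipande, J. Solomon and J. Walcher. Disk
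  enumeration on the quintic 3-fold. \emph{J. Amer. Math. Soc.} 21, 2008.

\bibitem[PZ14]{pz} A. Popa and A. Zinger. Mirror symmetry for closed,
  open, and unoriented Gromov--Witten invariants. \emph{Adv. Math.} 259,
  2014.

\bibitem[SV09]{sv} A. Schwarz and V. Vologodsky. Integrality theorems in
  the theory of topological strings. \emph{Nuclear Phys. B} 821, 2009.

\bibitem[SVW17]{svw} A. Schwarz, V. Vologodsky and J. Walcher.
  Integrality of framing and geometric origin of 2-functions. Preprint,
  2017.

\bibitem[Wal07]{walcher} J. Walcher. Opening mirror symmetry on the
  quintic. \emph{Comm. Math. Phys.} 276, 2007.

\bibitem[ZZ08]{zz} D. Zagier and A. Zinger. Some properties of
  hypergeometric series associated with mirror symmetry.
  \emph{Fields Inst. Commun.} 54, 2008.

\end{thebibliography}

\end{document}
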